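\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vep}{\varepsilon}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\din}{\partial_{\mathrm{in}}}
\DeclareMathOperator{\diam}{diam}
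\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title{The Imry--Ma Threshold for the Ising Model\\ in a Correlated Random Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ising model on $\Z^d$ keeps its ferromagnetic order in a weak i.i.d.\ Gaussian field exactly when $d\ge3$. If the field has covariance of order $|x|^{-a}$, a prediction going back to the 1980s says that order survives in these dimensions for $a>2$ and is lost for $a<2$. We prove this prediction and resolve the marginal case. For a stationary Gaussian field in $d\ge3$ with covariance of order $|x|^{-a}(\log|x|)^{-s}$, there is long-range order at low temperature and weak disorder \emph{if and only if $a>2$, or $a=2$ and $s>1$}. These are the cases in which the field has finite Coulomb energy per site. In particular, a field can destroy order even though its fluctuations on large cubes are negligible compared with their surface. Absence of order follows from an inequality of Mermin--Wagner type, valid for every stationary Gaussian field in every dimension. For the existence of order we prove a quenched Peierls condition, assuming only an upper bound on the covariances. As an application, the Ising model in a weak Gaussian free field orders exactly when $d\ge5$.
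\end{abstract}

\noindent\emph{MSC.} Primary 82B44, 60K35; secondary 60G15.\\
\emph{Keywords.} Coulomb energy, Gaussian concentration, Imry--Ma phenomenon, long-range dependence, random field Ising model.

\tableofcontents

\section{Introduction}

The random field Ising model is the basic test case for the effect of frozen impurities on a first-order phase transition. Its spins $\sigma_x\in\{-1,1\}$, $x\in\Z^d$, have the formal energy
\begin{equation}\label{eq:model}
H(\sigma)=-\sum_{x\sim y}\sigma_x\sigma_y-\vep\sum_x h_x\sigma_x ,
\end{equation}
where $h$ is a centered Gaussian field and $\vep>0$. Imry and Ma \cite{IM} compared the cost $L^{d-1}$ of reversing a cube of side $L$ with the total field on that cube. For i.i.d.\ $h$ the latter has order $\vep L^{d/2}$, which suggests that order survives when $d\ge3$. This was proved in \cite{Imb,BK}, and order was ruled out for $d\le 2$ in \cite{AW}.

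Suppose instead that $\EE h_xh_y\asymp|x-y|^{-a}$ with $a<d$. The total field on the cube now has order $\vep L^{d-a/2}$, and the same comparison puts the threshold at $a=2$ in every dimension $d\ge3$. This model has been studied in physics for four decades \cite{Nat,Bray,AH}. The existing proofs of order, however, are built on independence of the field. This leaves the following question.

\begin{center}
\emph{How fast must the correlations of a weak random field decay\\ for the Ising model to keep its long-range order?}
\end{center}

We answer it for all power laws, including their logarithmic corrections. The deciding quantity turns out to be the Coulomb energy of the field (Definition~\ref{def:energy}), which adds up contributions from all length scales. It gives the predicted exponent $2$, but at that exponent it disagrees with the comparison on a single cube.

\subsection{Main contributions}

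\emph{An example.} Let $d\ge3$, and let $h$ be stationary with covariance of order $|x|^{-a}(\log|x|)^{-s}$. Let $\sm$ be the spontaneous magnetization. Corollary~\ref{cor:power} shows that
\[
\begin{cases}
\sm>0\ \text{ at low temperature and small }\vep, & \text{if } a>2,\ \text{ or if } a=2,\ s>1,\\
\sm=0\ \text{ at every temperature and every }\vep>0, & \text{if } a<2,\ \text{ or if } a=2,\ s\le1.
\end{cases}
\]
When $a=2$ and $0<s\le1$, the total field on a cube has standard deviation $o(L^{d-1})$, and order is lost all the same.

The paper has three parts.
\begin{enumerate}
\item \emph{A bound on the magnetization.} Theorem~\ref{thm:unique} gives $\sm^2\le 2d/(\pi\vep^2\cE)$ for every stationary Gaussian field, where $\cE$ is its Coulomb energy per site. It also gives a bound in finite volume.
\item \emph{Long-range order.} Theorem~\ref{thm:order} proves order in $d\ge3$ for every centered Gaussian field whose covariances are $O(|x|^{-2}(\log|x|)^{-s})$ with $s>1$. The covariances need not be summable, positive or translation invariant.
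\item \emph{Exact thresholds.} The two theorems match for power laws with logarithmic corrections (Corollary~\ref{cor:power}), and in particular for the Gaussian free field (Corollary~\ref{cor:gff}).
\end{enumerate}

\subsection{Literature review}

For i.i.d.\ fields in $d\ge3$, Chalker \cite{Cha} and Fisher, Fr\"ohlich and Spencer \cite{FFS} controlled the field enclosed by all contours at once, in an approximation that ignores nested contours. Order was then proved by Imbrie \cite{Imb} at zero temperature and by Bricmont and Kupiainen \cite{BK} at low temperature. Ding and Zhuang \cite{DZ} found a short proof, and Ding, Liu and Xia \cite{DLX} reached every temperature below the critical one. The method of \cite{DZ} has been extended to long-range couplings \cite{ABM}.

In $d=2$, the theorem of Aizenman and Wehr \cite{AW} was first quantified by Chatterjee \cite{Chat}. Exponential decay was proved in \cite{DX,AHP}, and the correlation length was studied by Ding and Wirth \cite{DW}. General spin systems are treated in \cite{DHP}, and lattice gases in the recent papers \cite{ACHP,JKK}.

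Power-law correlated fields were analyzed by scaling and renormalization arguments by Nattermann \cite{Nat} and Bray \cite{Bray}, and numerically by Ahrens and Hartmann \cite{AH}. The survey \cite{LN} reports work of Littin on correlated fields for the one-dimensional chain with long-range couplings. For the model \eqref{eq:model} we know of no earlier proof of order in a field with power-law correlations, and of no earlier determination of the marginal case.

\subsection{Notation}

We write $|x|$ for the Euclidean norm and $\Lambda(x,r)=\{y\in\Z^d:\|y-x\|_\infty\le r\}$. Diameters are taken in $\|\cdot\|_\infty$. The word \emph{connected} refers to nearest neighbors, and \emph{$*$-connected} to neighbors in $\|\cdot\|_\infty$. For $A\subset\Z^d$, let $\partial A$ be the set of edges with exactly one endpoint in $A$, and let $\din A$ be the set of these endpoints.

Fix $\beta\in(0,\infty)$. For a finite set $A$ and a field $f\in\R^{\Z^d}$, let $\mu_A^\pm$ be the probability measure on configurations equal to $\pm1$ off $A$ with weights
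\[
\frac1{Z_A^\pm}\exp\Big(\beta\sum_{x\sim y,\ \{x,y\}\cap A\ne\emptyset}\sigma_x\sigma_y+\beta\sum_{x\in A}f_x\sigma_x\Big).
\]
Set
\[
\Delta(A)=\Delta_f(A)=\frac1{2\beta}\log\frac{Z_A^+}{Z_A^-},\qquad
m_A(x)=\tfrac12\big(\mu_A^+(\sigma_x)-\mu_A^-(\sigma_x)\big)\mathbf 1\{x\in A\}.
\]
With $\partial_z=\partial/\partial f_z$, the definitions give $\Delta(\emptyset)=0$ and
\begin{equation}\label{eq:basic}
\Delta_{-f}(A)=-\Delta_f(A),\qquad |\Delta(A)|\le|\partial A|,\qquad \partial_z\Delta(A)=m_A(z).
\end{equation}
By the FKG inequality \cite[Chapter 3]{FV}, $\mu_A^-\le\mu_B^-\le\mu_B^+\le\mu_A^+$ in the stochastic order when $A\subset B$. We call this \emph{monotonicity}. It implies $0\le m_B(x)\le m_A(x)\le1$ for $x\in A\subset B$.

Under $\PP$ and $\EE$ the field is $f=\vep h$, unless stated otherwise. For stationary $h$ put
\[
\sm_L=\EE\, m_{\Lambda(0,L)}(0)=\EE\,\mu^+_{\Lambda(0,L)}(\sigma_0),\qquad \sm=\lim_{L\to\infty}\sm_L .
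\]
By monotonicity, $\sm=0$ exactly when the Gibbs state is almost surely unique. The constants $C,c>0$ may change from line to line. Unless stated otherwise, they depend only on $d$ and on the exponent $s$ of Assumption~\ref{asn:decay}.

\section{Absence of order under infinite Coulomb energy}

In this section $d\ge1$ is arbitrary.

\begin{assumption}\label{asn:stat}
The field $h$ is centered, stationary and Gaussian, with covariance
$K(x)=\EE h_0h_x=\int_{[-\pi,\pi)^d}e^{i\xi\cdot x}\,\nu(d\xi)$ and $K(0)>0$.
\end{assumption}

\begin{definition}[Coulomb energy]\label{def:energy}
Let $\omega(\xi)=\sum_{i=1}^d2(1-\cos\xi_i)$. For $\delta>0$ set
\[
\cE_\delta=\int\frac{\nu(d\xi)}{\omega(\xi)+\delta},\qquad \cE=\lim_{\delta\downarrow0}\cE_\delta\in(0,\infty].
\]
\end{definition}

If the $h_x$ are viewed as charges, $\cE$ is the mean square of the electric field that they generate.

\begin{theorem}\label{thm:unique}
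Under Assumption~\ref{asn:stat}, for all $\beta,\vep,\delta>0$ and all integers $L\ge2$,
\begin{equation}\label{eq:finite}
\vep\,\sm_{2L}\sqrt{\cE_\delta}\ \le\ \sqrt{\frac{2d}{\pi}}+C\sqrt{\frac{\log L}{\delta L^2}},
\end{equation}
where $C$ depends only on $d$. Consequently
\[
\sm^2\le\frac{2d}{\pi\,\vep^2\,\cE}.
\]
In particular, if $\cE=\infty$, then the Gibbs state is almost surely unique for every $\beta$ and every $\vep>0$.
\end{theorem}

\begin{rem}[Comparison with \cite{AW}]
For an i.i.d.\ field, $\cE=\infty$ exactly when $d\le2$. So the theorem contains the Gaussian Ising case of \cite{AW}, although in that case \eqref{eq:finite} is much weaker than the exponential bounds of \cite{DX,AHP}. As in \cite{AW}, the starting point is $|\Delta(A)|\le|\partial A|$. There it is applied to a cube. We apply it to the level sets of the electric potential of $h$, which lets all scales contribute together. Domains adapted to the disorder were used, also with monotonicity, in \cite{DW}.
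\end{rem}

\section{Long-range order in dimensions $d\ge3$}

We now give up stationarity and impose a decay condition.

\begin{assumption}\label{asn:decay}
We have $d\ge3$, and $h$ is a centered Gaussian field such that, for some $s>1$,
\[
|\EE h_xh_y|\le\kappa(x-y)\quad\text{for all }x,y,\qquad \kappa(x):=\frac1{(1+|x|)^2\,(\log(e+|x|))^{s}} .
\]
\end{assumption}

A constant in front of $\kappa$ can be absorbed into $\vep$.

\begin{definition}[Droplet]
A droplet is a finite nonempty set $A\subset\Z^d$ such that $A$ and $\Z^d\setminus A$ are both connected.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:order}
Under Assumption~\ref{asn:decay} there are $\beta_0=\beta_0(d)$ and $\vep_0,c>0$, depending only on $d$ and $s$, such that for all $\beta\ge\beta_0$, $0<\vep\le\vep_0$ and $x\in\Z^d$,
\begin{equation}\label{eq:peierls}
\PP\Big(|\Delta(A)|\le\tfrac12|\partial A|\ \text{ for every droplet }A\ni x\Big)\ge1-e^{-c/\vep^2}.
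\end{equation}
On this event, $\mu_B^+(\sigma_x=-1)\le e^{-\beta}$ and $\mu_B^-(\sigma_x=1)\le e^{-\beta}$ for every finite $B\ni x$. In particular, if $h$ is stationary, then $\sm\ge1-2e^{-\beta}-2e^{-c/\vep^2}$.
\end{theorem}

An informal computation, which is not used in the proofs, explains the condition $s>1$. Bending a flat interface of size $r$ by a slope $\theta$ costs about $\theta^2r^{d-1}$. It sweeps out a volume $\theta r^d$, and so gains about $\vep\theta r^d\sqrt{\kappa(r)}$ from the field. The best $\theta$ lowers the surface tension by about $\vep^2r^2\kappa(r)$. These losses are summable over dyadic $r$ exactly when $s>1$.

\begin{rem}[Comparison with \cite{DZ}]
Ding and Zhuang reverse the field inside a droplet together with the spins. This preserves the law of an i.i.d.\ symmetric field, but not that of a correlated one. We use only the global symmetry $h\mapsto-h$, and bound $\Delta(A)$ directly. The proof has three ingredients.

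(i) We approximate $\Delta(A)$ by the sum over $A$ of an effective field computed in blocks (Lemma~\ref{lem:block}). Its definition combines sequential increments of the free energy, as in \cite{GK}, with the inclusion--exclusion of Kikuchi \cite{Kik}. The smooth averages of this field concentrate as well as those of $h$ do.

(ii) We telescope over scales and let the block length grow with the scale. Level-dependent blocks are also used in chaining for mixing sequences \cite{DMR,DM}. Here each level gives a local weight on $\din A$, which we control by a bound on greedy lattice animals \cite{CGGK} for long-range dependent weights (Lemma~\ref{lem:animal}). The argument is closed by an induction on the size of the droplet, as in Zahradn\'ik's form of Pirogov--Sinai theory \cite{Zah}.

(iii) Adding the contributions of the dyadic scales in absolute value would need at least $s>2$. To reach $s>1$ we prove a square function inequality (Proposition~\ref{prop:square}). It moves flux into the plane tangent to the boundary of the droplet. Related uses of orthogonality appear in Uchiyama's construction \cite{Uch} and in the Leighton--Shor theorem \cite{LS}, \cite[Chapter 4]{Tal}.
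\end{rem}

\begin{rem}[Zero temperature]
The bound \eqref{eq:finite} and the bound $\EE\mu_B^+(\sigma_x=-1)\le e^{-\beta}+e^{-c/\vep^2}$ concern finite volumes, and their constants are free of $\beta$. Letting $\beta\to\infty$ gives the same bounds for ground states.
\end{rem}

\section{Applications}

\subsection{Power laws with logarithmic corrections}

Let $a>0$ and $s\in\R$, and consider covariances with
\begin{equation}\label{eq:power}
K(x)\asymp(1+|x|)^{-a}(\log(e+|x|))^{-s},
\end{equation}
meaning that the ratio of the two sides lies between two positive constants. They exist for all such $a$ and $s$: take $K(x)=\sum_{j\ge0}2^{-aj}(1+j)^{-s}\exp(-|x|^2/4^j)$.

\begin{cor}\label{cor:power}
Let $d\ge3$, and suppose that Assumption~\ref{asn:stat} and \eqref{eq:power} hold. The following are equivalent:
\begin{enumerate}
\item $\sm>0$ for some $\beta,\vep>0$;
\item $\sm>0$ for all sufficiently large $\beta$ and all sufficiently small $\vep$;
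\item $\cE<\infty$;
\item $a>2$, or $a=2$ and $s>1$.
\end{enumerate}
If $a=2$ and $s<1$, then $\sm_L\le C\vep^{-1}(\log L)^{-(1-s)/2}$ for all $\beta,\vep>0$ and $L\ge4$, with $C$ depending only on $d$ and $K$.
\end{cor}

\subsection{The Gaussian free field}

The free field on $\Z^d$, $d\ge3$, has covariance of order $(1+|x|)^{2-d}$, which is not summable in any dimension.

\begin{cor}\label{cor:gff}
Let $h$ be the Gaussian free field. If $d\ge5$, there is long-range order at low temperature and weak disorder. If $d\in\{3,4\}$, the Gibbs state is almost surely unique for all $\beta,\vep>0$. For $d=4$ we have $\sm_L\le C/(\vep\sqrt{\log L})$ for $L\ge4$.
\end{cor}

\section{Conclusion and future research}

For covariances of the form \eqref{eq:power} in $d\ge3$, the Ising model withstands a weak Gaussian field exactly when the field has finite Coulomb energy. Three questions are not settled here.
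\begin{itemize}
\item \textbf{Higher temperatures.} Theorem~\ref{thm:order} needs $\beta\ge\beta_0(d)$. We expect order at weak disorder at every temperature below the critical one, as in \cite{DLX}.
\item \textbf{General covariances.} Finite Coulomb energy is always necessary for order. We do not claim that it is always sufficient. Proposition~\ref{prop:square} loses powers of an iterated logarithm of the length scale, and a finer criterion would have to account for them.
\item \textbf{Other spin systems.} Both proofs use monotonicity, so the Potts model in a correlated field needs another argument.
\end{itemize}

\appendix

\section{Proofs of main results}

Section~\ref{sec:aux} states the tools for Theorem~\ref{thm:order}, which are proved in Appendix~\ref{sec:supp}. Section~\ref{sec:pfunique} proves Theorem~\ref{thm:unique} and does not use them. Section~\ref{sec:pforder} proves Theorem~\ref{thm:order}.

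\subsection{Auxiliary lemmas}\label{sec:aux}

Here, in Section~\ref{sec:pforder} and in Appendix~\ref{sec:supp}, Assumption~\ref{asn:decay} is in force and $\vep\le1$.

We use two known facts about droplets. The set $\din A$ of a droplet is $*$-connected \cite{Tim}. The number of droplets that contain a given vertex and have $|\partial A|=n$ is at most $e^{C(d)n}$ \cite{LM}. Every droplet also satisfies the elementary bounds
\begin{equation}\label{eq:geom}
\begin{gathered}
\diam A\le|\din A|\le|\partial A|\le2d\,|\din A|,\\
|A|\le(1+\diam A)|\partial A|,\qquad |A|\le|\partial A|^{d/(d-1)},
\end{gathered}
\end{equation}
the last of which is the isoperimetric inequality.

\emph{Concentration.} For finitely supported $a,b:\Z^d\to[0,\infty)$ write $\langle a,b\rangle_\kappa=\sum_{x,y}a(x)b(y)\kappa(x-y)$. Let $\cU$ be the set of $\zeta\in\R^{\Z^d}$ such that
\begin{equation}\label{eq:U}
\Big(\sum_xa(x)|\zeta_x|\Big)^2\le\langle a,a\rangle_\kappa\quad\text{for all such }a.
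\end{equation}
A function $F$ of finitely many coordinates of $f$ is \emph{$\tau$-regular} if $|F(f+t\zeta)-F(f)|\le\tau|t|$ for all $f$, all $\zeta\in\cU$ and all $t\in\R$. Maxima and absolute values of $\tau$-regular functions are $\tau$-regular.

\begin{lemma}\label{lem:conc}
Let $F,F_1,\dots,F_J$ be $\tau$-regular.
\begin{enumerate}
\item[(a)] If $\PP(F\le b)\ge1/2$, then $\PP(F>b+t)\le\exp(-t^2/(2\vep^2\tau^2))$ for $t>0$.
\item[(b)] $\EE\max_{i\le J}|F_i-\EE F_i|^2\le C\vep^2\tau^2\log(2J)$.
\end{enumerate}
Moreover, if $\zeta\in\cU$ and $1\le|B|\le q$, then
\begin{equation}\label{eq:CM}
\sum_{x\in B}|\zeta_x|\le Cq^{1-1/d}(\log(e+q))^{-s/2}.
\end{equation}
\end{lemma}

The next lemma bounds averages over arbitrarily large connected sets by a maximum over a box of fixed size.

\begin{lemma}\label{lem:animal}
For $z\in\Z^d$, let $X(z)\ge0$ be a function of $f|_{\Lambda(z,L)}$, $L\ge1$, that is $\lambda$-Lipschitz in each coordinate. Let $\cM_q(X;z)$ be the maximum of $|B|^{-1}\sum_{x\in B}X(x)$ over $*$-connected sets $B\subset\Lambda(z,8q^2)$ with $|B|\ge q$. Then, for all $q,N\in\{1,2,4,\dots\}$,
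\[
\EE\,\cM_q(X;z)\le\sup_{y}\,\EE\max_{x\in\Lambda(y,3^dN^2)}X(x)+C\vep\lambda L^dN^{-1/(2d)} .
\]
\end{lemma}

\emph{Sequential increments.} For $x\in B$, let $B_x$ be the set of $y\in B$ with $y\preceq x$ in the lexicographic order. For finite $B$ put
\[
g_B(x)=\Delta(B_x)-\Delta(B_x\setminus\{x\}),\qquad\text{so that}\qquad \Delta(B)=\sum_{x\in B}g_B(x).
\]
We say that $B$ is \emph{$r$-stable at $x$} if $|\Delta(A)|\le|\partial A|/2$ for every droplet $A\ni x$ with $\din A\subset B$ and $\diam A\ge r$. This property passes to subsets of $B$.

\begin{lemma}\label{lem:local}
We always have $|g_B(x)|\le4d$. There is $\beta_0(d)$ such that the following hold for $\beta\ge\beta_0$ and finite $B\ni x$.
\begin{enumerate}
\item[(a)] If $B$ is $0$-stable at $x$, then $\mu_B^\pm(\sigma_x=\mp1)\le e^{-\beta}$.
\item[(b)] If $B_x$ is $r$-stable at $x$, then $|g_B(x)-g_{B\cap\Lambda(x,r)}(x)|\le e^{-r}$.
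\end{enumerate}
\end{lemma}

\emph{The effective field.} Let $R\ge2$ be even. For $i\in\Z$, call $[iR,(i+1)R)\cap\Z$ a short interval and $[iR,(i+2)R)\cap\Z$ a long one. A \emph{block} $Q$ is a product of $d$ such intervals, and $\sgn Q$ is $-1$ raised to the number of short factors. Each vertex lies in $3^d$ blocks. For any $A\subset\Z^d$ and $x\in A$, define
\[
g_A^R(x)=\sum_{Q\ni x}\sgn Q\;g_{A\cap Q}(x),\qquad g^R=g^R_{\Z^d}.
\]
Functions on $\Z^d$ are extended to $\R^d$ as constants on the cubes $\square_x=x+[-\frac12,\frac12)^d$. We write $u_A$ for the extension of $\mathbf 1_A$, and $\iota_j(y)=2^{-jd}\,\mathbf 1\{|y|\le2^{j+4}\}$.

\begin{lemma}\label{lem:block}
Let $\beta\ge\beta_0$.
\begin{enumerate}
\item[(a)] $g_A^R(x)$ is odd in $f$, bounded by $C$, and $3^d$-Lipschitz in each coordinate of $f$. It depends on $A$ and $f$ only within $\Lambda(x,2R)$.
\item[(b)] If $r\le R/2$ and $A_x\cap\Lambda(x,2R)$ is $r$-stable at $x$, then
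\[
|g_A^R(x)-g_{A\cap\Lambda(x,r)}(x)|\le3^de^{-r}.
\]
\item[(c)] Let $2^j\ge R^{d+1}$. Let $\varphi\in C^1(\R^d)$ be supported in $\{|y|\le2^{j+3}\}$, with $|\varphi|+2^j|\nabla\varphi|\le2^{-jd}$. Then, for all $f$, $y\in\R^d$ and $z\in\Z^d$,
\[
|\partial_z(\varphi*g^R)(y)|\le C\iota_j(z-y).
\]
\end{enumerate}
\end{lemma}

\emph{Scales.} Fix a smooth even probability density $\rho$ supported in the unit ball, and set
\[
\rho_j=2^{-jd}\rho(2^{-j}\,\cdot),\qquad p_j=\rho_0*\dots*\rho_j,\qquad \pi_j=p_j*p_j .
\]
Then $p_j$ is supported in $\{|y|\le2^{j+1}\}$, and its derivatives of order $i\le2$ are bounded by $C2^{-j(d+i)}$. For $k\ge0$ put
\[
R_k=2^{2^k},\qquad n_k=(d+1)2^k,\qquad L_k=2^{3n_k},\qquad \ell_k=\lceil\log_2n_k\rceil .
\]
Note that $R_{k+1}=R_k^2$, $n_{k+1}=2n_k$ and $2^{n_k}=R_k^{d+1}$.

\begin{prop}\label{prop:square}
Let $\beta\ge\beta_0$. For every $k$ there are functions $S_k(z)\ge0$ of $f$, indexed by $z\in\Z^d$, with the following properties.
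\begin{enumerate}
\item[(a)] For every $f$ and every finite $A$,
\[
\Big|\int g^{R_k}\cdot\big((\pi_{n_k}-\pi_{n_{k+1}})*u_A\big)\Big|^2\le C\ell_k\,|\din A|\sum_{z\in\din A}S_k(z)^2 .
\]
\item[(b)] $S_k(z)^2$ depends only on $f|_{\Lambda(z,L_k)}$ and is $C$-Lipschitz in each coordinate.
\item[(c)] For every finite nonempty $B$, we have $\EE\max_{z\in B}S_k(z)^2\le C\ell_k^3\,n_k^{-s}\,(n_k+\log|B|)$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem~\ref{thm:unique}}\label{sec:pfunique}

Rescaling $h$ and $\vep$, we may assume $K(0)=1$. Let $G_\delta$ be the summable kernel on $\Z^d$ with Fourier transform $1/(\omega+\delta)$. Put $\phi=G_\delta*h$ and $\Gamma(x-y)=\EE\phi_xh_y$. The spectral representation gives
\begin{equation}\label{eq:phi}
\Gamma(x)\le\Gamma(0)=\cE_\delta,\qquad \sum_{i=1}^d\EE(\phi_{x+e_i}-\phi_x)^2\le\cE_\delta,\qquad \EE\phi_x^2\le\cE_\delta/\delta .
\end{equation}
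Let $\Lambda=\Lambda(0,L)$. For $w\in\R^\Lambda$ define
\[
D(w;f)=t_0\,\Delta_f(\Lambda)+\int_{t_0}^\infty\Delta_f(\{x\in\Lambda:w_x>t\})\,dt,
\]
which does not depend on the choice of $t_0\le\min w$. This is the Choquet (or Lov\'asz) extension of the set function $\Delta_f$. We bound $\EE D(\phi;\vep h)$ from both sides.

\textbf{Upper bound.} Take $t_0=\min w$ and use $|\Delta(A)|\le|\partial A|$. An edge $\{x,y\}\subset\Lambda$ lies in $\partial\{w>t\}$ for a set of $t$ of length $|w_x-w_y|$. Hence
\[
|D(w;f)|\le\sum_{x\sim y,\ x,y\in\Lambda}|w_x-w_y|+3|\partial\Lambda|\max_\Lambda|w| .
\]
By \eqref{eq:phi}, the Cauchy--Schwarz inequality and the usual bound on Gaussian maxima,
\begin{equation}\label{eq:upper}
\EE D(\phi;\vep h)\le|\Lambda|\sqrt{2d\,\cE_\delta/\pi}+3|\partial\Lambda|\sqrt{2\log(2|\Lambda|)\,\cE_\delta/\delta}.
\end{equation}

\textbf{Lower bound.} For $y\in\Lambda$, \eqref{eq:basic} gives
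\[
D_y(w;f):=\partial_yD(w;f)=t_0\,m_\Lambda(y)+\int_{t_0}^{w_y}m_{\{w>t\}}(y)\,dt .
\]
Adding a constant $t$ to $w$ adds $t\,m_\Lambda(y)$ to $D_y$. Lowering the coordinates $w_x$ with $x\ne y$ shrinks the level sets, so by monotonicity it cannot decrease $D_y$. The function $\Gamma(0)-\Gamma(\cdot-y)$ is nonnegative and vanishes at $y$. Therefore, for all $w$ and $f$,
\begin{equation}\label{eq:mono}
t\mapsto D_y\big(w+t\Gamma(\cdot-y);f\big)-t\,\cE_\delta\, m_\Lambda(y)=D_y\big(w-t[\Gamma(0)-\Gamma(\cdot-y)];f\big)
\end{equation}
is nondecreasing.

Let $h'$ be an independent copy of $h$. For $\theta\in[0,\pi/2]$, the fields
\[
h^\theta=h\sin\theta+h'\cos\theta,\qquad \dot h^\theta=h\cos\theta-h'\sin\theta
\]
are again independent copies of $h$. Write $\phi=w+\dot h^\theta_y\cos\theta\;\Gamma(\cdot-y)$. The pair $(w,h^\theta)$ is uncorrelated with the standard Gaussian variable $\dot h_y^\theta$, and hence independent of it. A centered variable has nonnegative covariance with any nondecreasing function of itself. So, conditioning on $(w,h^\theta)$ and using \eqref{eq:mono},
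\[
\EE\big[\dot h_y^\theta\,D_y(\phi;\vep h^\theta)\big]\ge\cos\theta\;\cE_\delta\;\EE m_\Lambda(y)\ge\cos\theta\;\cE_\delta\,\sm_{2L}.
\]
The last step uses $\Lambda\subset\Lambda(y,2L)$. Since $D$ is odd in $f$, and $h'$ is symmetric and independent of $\phi$, we have $\EE D(\phi;\vep h')=0$. Thus
\[
\EE D(\phi;\vep h)=\vep\int_0^{\pi/2}\sum_{y\in\Lambda}\EE\big[\dot h_y^\theta\,D_y(\phi;\vep h^\theta)\big]\,d\theta\ge\vep\,|\Lambda|\,\cE_\delta\,\sm_{2L},
\]
where Fubini's theorem applies because $|D_y(w;f)|\le3\max|w|$. Comparison with \eqref{eq:upper} proves \eqref{eq:finite}. Letting $L\to\infty$ and then $\delta\downarrow0$ gives the bound on $\sm$.\qed

\subsection{Proof of Theorem~\ref{thm:order}}\label{sec:pforder}

Take $\beta_0$ from Lemma~\ref{lem:local}, and put $\gamma=(s-1)/3$. Let $\cD_k(z)$ be the set of droplets $A\subset\Lambda(z,2R_{k+1})$ with $\diam A\ge R_k/2$, and define
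\[
\Phi_k(z)=\max_{A\in\cD_k(z)}\frac{|\Delta(A)|}{|\partial A|}.
\]
We will choose $k_0$ large and then $\vep_0$ small, and prove by induction on $k\ge k_0$ that
\[
\PP\big(\Phi_k(z)\le\tfrac14\big)\ge\tfrac12\quad\text{for all }z\in\Z^d. \tag{$\mathrm P_k$}
\]
In Steps 1--5, the constants $C,c$ do not depend on $k$, $k_0$, $\vep$ or $\beta$.

\textbf{Step 1: From the median to the tail.} Apply \eqref{eq:CM} with $q=|\partial A|^{d/(d-1)}$. With \eqref{eq:basic} and \eqref{eq:geom}, it shows that $\Phi_k(z)$ is $C2^{-ks/2}$-regular. So $(\mathrm P_k)$ and Lemma~\ref{lem:conc}(a) imply
\begin{equation}\label{eq:boost}
\PP\big(\Phi_k(z)>\tfrac12\big)\le\exp(-c\,2^{ks}/\vep^2).
\end{equation}
Because $s>1$, this decays faster than every power of $L_k$.

\textbf{Step 2: Decomposition over scales.} For a finite set $A$, let $\bar u_k(x)=\int_{\square_x}\pi_{n_k}*u_A\in[0,1]$ and
\[
\Theta_k(A)=\sum_{x\in A}g_A^{R_k}(x)-\sum_{x\in\Z^d}g^{R_k}(x)\,\bar u_k(x).
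\]
Put $\delta_A=g_A^{R_{k+1}}-g_A^{R_k}$, and let $\eta_k(x)$ be the maximum of $|\delta_{A'}(x)|$ over all sets $A'\ni x$. Then
\begin{align*}
\Theta_{k+1}(A)-\Theta_k(A)&=\sum_{x\in\Z^d}\big[\mathbf 1_A(x)\,\delta_A(x)-\delta_{\Z^d}(x)\,\bar u_{k+1}(x)\big]\\
&\quad+\int g^{R_k}\cdot\big((\pi_{n_k}-\pi_{n_{k+1}})*u_A\big).
\end{align*}
Each square bracket is at most $2\eta_k(x)$ in absolute value. If $\Lambda(x,L_k)$ does not meet $\din A$, then this box lies inside $A$ or is disjoint from $A$. In both cases the bracket vanishes, because $L_k\ge\max(2R_{k+1},\,2^{n_{k+1}+2}+1)$. To the integral we apply Proposition~\ref{prop:square}(a) and the inequality between the arithmetic and geometric means. This gives
\begin{equation}\label{eq:incr}
|\Theta_{k+1}(A)-\Theta_k(A)|\le\sum_{z\in\din A}X_k(z),
\end{equation}
where
\[
X_k(z)=2\sum_{x\in\Lambda(z,L_k)}\eta_k(x)+C\big(n_k^{-\gamma}+n_k^{\gamma}\,\ell_k\,S_k(z)^2\big).
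\]
The same cancellation away from $\din A$ occurs in $\Theta_{k_0}(A)$. Also, $g_A^R(x)$ vanishes at $f=0$ and is Lipschitz in $f$. Therefore
\begin{equation}\label{eq:init}
|\Theta_{k_0}(A)|\le\sum_{z\in\din A}X_*(z),\qquad X_*(z)=CL_{k_0}^d\sum_{y\in\Lambda(z,2L_{k_0})}|f_y| .
\end{equation}

\textbf{Step 3: Averages of the weights.} Lemma~\ref{lem:animal} with $N=1$ gives $\EE\cM_q(X_*;z)\le C(k_0)\vep$ for every $z$ and every power of two $q$. We claim that $(\mathrm P_k)$ implies, for all such $z$ and $q$,
\begin{equation}\label{eq:avg}
\EE\,\cM_q(X_k;z)\le C2^{-\gamma k}.
\end{equation}

Suppose that $\Phi_k(x)\le1/2$. A droplet $A$ lies in any box that contains $\din A$. So $\Lambda(x,2R_{k+1})$ is $R_k/2$-stable at $x$. Lemma~\ref{lem:block}(b) with $r=R_k/2$, applied to both $R_k$ and $R_{k+1}$, gives $\eta_k(x)\le2\cdot3^de^{-R_k/2}$. In all cases $\eta_k(x)\le C$. Hence \eqref{eq:boost} yields
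\begin{equation}\label{eq:eta}
\EE\,\eta_k(x)\le C\exp(-c\,2^{ks}).
\end{equation}
By Lemma~\ref{lem:block}(a) and Proposition~\ref{prop:square}(b), Lemma~\ref{lem:animal} applies to $X_k$ with $L=2L_k$ and $\lambda=CL_k^d$. Choose $N=L_k^{2d(2d+1)}$, so that the last term in that lemma is at most $C/L_k$. The box $\Lambda(y,3^dN^2)$ has at most $\exp(C2^k)$ points. We bound the maximum of the first part of $X_k$ over this box by its sum, and use \eqref{eq:eta}. For the second part we use Proposition~\ref{prop:square}(c). The result is
\[
\EE\max_{\Lambda(y,3^dN^2)}X_k\le C\exp(C2^k-c\,2^{ks})+Cn_k^{-\gamma}+C\ell_k^4\,n_k^{\gamma+1-s}.
\]
Since $s>1$ and $\gamma+1-s=-2\gamma$, this proves \eqref{eq:avg}.

\textbf{Step 4: The block approximation is small.} Let $k\ge k_0$, assume $(\mathrm P_i)$ for $k_0\le i<k$, and fix $z$. Since $\pi_{n_k}$ is even,
\[
\sum_{x\in A}g_A^{R_k}(x)=\Theta_k(A)+\sum_{x\in A}F(x),\qquad F(x):=\int_{\square_x}\pi_{n_k}*g^{R_k}.
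\]
Each $F(x)$ is odd in $f$, and hence centered. It is $C2^{-n_k}$-regular by Lemma~\ref{lem:block}(c) and \eqref{eq:CM}. So Lemma~\ref{lem:conc}(b) gives
\[
\EE\max_{\Lambda(z,2R_{k+1})}|F|\le CR_k^{-d-1}\sqrt{\log R_k}\le CR_k^{-3}.
\]
Put $q=R_k/2$, so that $8q^2=2R_{k+1}$. For $A\in\cD_k(z)$, the set $\din A$ is $*$-connected, lies in $\Lambda(z,8q^2)$ and has at least $q$ points. Moreover $|A|\le5R_k^2|\partial A|$. By \eqref{eq:incr} and \eqref{eq:init},
\begin{equation}\label{eq:Xi}
\Big|\sum_{x\in A}g_A^{R_k}(x)\Big|\le\Xi\,|\partial A|\quad\text{for all }A\in\cD_k(z),
\end{equation}
where
\[
\Xi=\cM_q(X_*;z)+\sum_{i=k_0}^{k-1}\cM_q(X_i;z)+5R_k^2\max_{\Lambda(z,2R_{k+1})}|F| .
\]
Step 3 gives $\EE\,\Xi\le C(k_0)\vep+C2^{-\gamma k_0}+C/R_{k_0}$. This is at most $1/16$ if $k_0$ is large and $\vep\le\vep_0(k_0)$. Then $\PP(\Xi\le1/8)\ge1/2$.

\textbf{Step 5: Closing the induction.} We show that $\Xi\le1/8$ implies $\Phi_k(z)\le1/4$. Suppose not, and choose $A\in\cD_k(z)$ of least cardinality with $|\Delta(A)|>|\partial A|/4$. Let $x^*$ be the lexicographically last vertex of $A$. It belongs to $\din A$.

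We claim that $A_x$ is $R_k/2$-stable at $x$ for every $x\in A\setminus\{x^*\}$. Let $A'$ be a droplet with $\din A'\subset A_x$ and $\diam A'\ge R_k/2$. The set $\Z^d\setminus A$ is connected, infinite and disjoint from $\din A'$. It is therefore disjoint from $A'$, that is, $A'\subset A$. Also $A'\ne A$, because $x^*\notin A_x$. Thus $A'\in\cD_k(z)$ is smaller than $A$, and $|\Delta(A')|\le|\partial A'|/4$. This proves the claim.

Lemmas~\ref{lem:local}(b) and~\ref{lem:block}(b) now give $|g_A(x)-g_A^{R_k}(x)|\le Ce^{-R_k/2}$ for $x\ne x^*$. At $x^*$ the difference is at most $C$. Summing over $A$, and using \eqref{eq:Xi} and $|\partial A|\ge R_k/2$, we get
\[
\frac{|\Delta(A)|}{|\partial A|}\le\frac18+CR_k^2e^{-R_k/2}+\frac C{R_k}\le\frac14
\]
if $k_0$ is large. This contradiction proves $(\mathrm P_k)$. The argument includes the base case $k=k_0$, where the hypothesis of Step 4 is empty.

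\textbf{Step 6: Conclusion.} Now $k_0=k_0(d,s)$ is fixed. Let $A\ni x$ be a droplet. If $R_k/2\le\diam A<R_{k+1}/2$ for some $k\ge k_0$, then $A\in\cD_k(x)$. Otherwise $A\subset\Lambda(x,R_{k_0})$, and \eqref{eq:basic} gives $|\Delta(A)|\le\vep\sum_{y\in\Lambda(x,R_{k_0})}|h_y|$. By \eqref{eq:boost}, the event in \eqref{eq:peierls} fails with probability at most
\[
\sum_{k\ge k_0}\exp(-c\,2^{ks}/\vep^2)+\PP\Big(\vep\sum_{y\in\Lambda(x,R_{k_0})}|h_y|>\tfrac12\Big).
\]
This is at most $e^{-c/\vep^2}$ after decreasing $c$ and $\vep_0$. On that event every finite $B\ni x$ is $0$-stable at $x$, and Lemma~\ref{lem:local}(a) gives the remaining assertions.\qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
We have $\cE_\delta=\sum_xG_\delta(x)K(x)$. Here $G_\delta(x)=\int_0^\infty e^{-\delta t}P_t(x)\,dt$, where $P_t$ is the transition kernel of the simple random walk that crosses each edge at rate one. Standard estimates for this walk \cite[Chapters 2 and 4]{LL} give $0\le G_\delta(x)\le C(1+|x|)^{2-d}$, and $G_\delta(x)\ge c(1+|x|)^{2-d}$ when $\delta\le1$ and $|x|\le\delta^{-1/2}$. With constants depending on $K$, it follows that
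\[
c\sum_{1\le r\le\delta^{-1/2}}\frac{r^{1-a}}{(\log(e+r))^s}\le\cE_\delta\le C\sum_{r\ge1}\frac{r^{1-a}}{(\log(e+r))^s}.
\]
So 3 and 4 are equivalent. Under 4, a positive multiple of $h$ satisfies Assumption~\ref{asn:decay} with some exponent larger than $1$, and Theorem~\ref{thm:order} gives 2. Clearly 2 implies 1, and 1 implies 3 by Theorem~\ref{thm:unique}.

If $a=2$ and $s<1$, take $\delta=L^{-2}\log L$ in \eqref{eq:finite}. The lower bound above gives $\cE_\delta\ge c(\log L)^{1-s}$. The stated rate follows because $\sm_L$ is nonincreasing in $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gff}]
Apply Corollary~\ref{cor:power} with $a=d-2$ and $s=0$.
\end{proof}

\section{Proofs of the auxiliary results}\label{sec:supp}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
On the finite set of coordinates involved, write $h=\Sigma\xi$ with $\xi$ a standard Gaussian vector. Let $e$ be a unit vector and let $\zeta=\Sigma e$, extended by zero. For $a\ge0$ put $b(x)=a(x)\sgn\zeta_x$. Then
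\[
\Big(\sum_xa(x)|\zeta_x|\Big)^2=(e\cdot\Sigma^{\top}b)^2\le|\Sigma^\top b|^2=\operatorname{Var}\Big(\sum_xb(x)h_x\Big)\le\langle a,a\rangle_\kappa .
\]
So $\zeta\in\cU$, and $\xi\mapsto F(\vep\Sigma\xi)$ is $\vep\tau$-Lipschitz. By Gaussian concentration \cite{Led}, such a function exceeds its median, or its mean, by more than $t$ with probability at most $\exp(-t^2/(2\vep^2\tau^2))$. This is (a), and (b) follows by a union bound and integration.

For \eqref{eq:CM}, split $\sum_{y\in B}\kappa(x-y)$ according to whether $|x-y|\le q^{1/d}$. Since $d\ge3$, both parts are at most $Cq^{1-2/d}(\log(e+q))^{-s}$. Now use \eqref{eq:U} with $a=\mathbf 1_B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:animal}]
If $q\le N$, then $\Lambda(z,8q^2)\subset\Lambda(z,3^dN^2)$ and there is nothing to prove. Assume $q>N$.

A finite $*$-connected set with at least $p$ points can be partitioned into $*$-connected sets with between $p$ and $3^dp$ points. Indeed, if it has more than $3^dp$ points, root a spanning tree and take a deepest vertex whose subtree has at least $p$ points. This subtree has at most $(3^d-1)p$ points. Its complement is connected and has more than $p$ points, so we can remove the subtree and repeat.

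Let $W_p(y)$ be the largest average of $X$ over a $*$-connected set $B\ni y$ with $p\le|B|\le3^dp$. The partition shows that
\[
W_{2p}(y)\le\max_{\Lambda(y,\,2\cdot3^dp)}W_p,\qquad \cM_q(X;z)\le\max_{\Lambda(z,8q^2)}W_q .
\]
For $\zeta\in\cU$ and such a set $B$, \eqref{eq:CM} gives
\[
\frac\lambda{|B|}\sum_{t\in\Lambda(0,L)}\ \sum_{x\in B+t}|\zeta_x|\le C\lambda L^dp^{-1/d}.
\]
So $W_p(y)$ is $C\lambda L^dp^{-1/d}$-regular. Put $w_p=\sup_y\EE W_p(y)$. Lemma~\ref{lem:conc}(b) yields
\[
w_{2p}\le w_p+C\vep\lambda L^dp^{-1/(2d)},\qquad \EE\cM_q(X;z)\le w_q+C\vep\lambda L^dq^{-1/(2d)}.
\]
Sum the first bound over $p=N,2N,\dots,q/2$, and use $W_N(y)\le\max_{\Lambda(y,3^dN)}X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $t$ be the number of neighbors of $x$ outside $B_x$. Fixing the spin at $x$ gives
\[
\mu^\pm_{B_x}(\sigma_x=\pm1)=e^{\beta(t\pm f_x)}\,Z^\pm_{B_x\setminus\{x\}}\big/Z^\pm_{B_x}.
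\]
Hence
\begin{equation}\label{eq:cavity}
g_B(x)=f_x+\frac1{2\beta}\log\frac{\mu^-_{B_x}(\sigma_x=-1)}{\mu^+_{B_x}(\sigma_x=1)} .
\end{equation}
Given all other spins, the probability of $\sigma_x=\pm1$ is within a factor $e^{4d\beta}$ of $e^{\pm\beta f_x}/(2\cosh\beta f_x)$. So $|g_B(x)|\le4d$.

\emph{The Peierls bound.} Let $B$ be $r$-stable at $x$. Suppose that $x$ lies in a connected cluster of minus spins of diameter at least $r$, in a configuration equal to $+1$ off $B$. Add to this cluster the finite components of its complement. We obtain a droplet $A\ni x$ with $\diam A\ge r$ and $\din A\subset B$. Its spins on $\din A$ are minus, and all its outer neighbors are plus.

Fix such an $A$, and condition on spins off $A$ that are plus on its outer neighbors. The conditional law on $A$ is $\mu^+_{A\cap B}$. By monotonicity, the $\mu_B^+$-probability of obtaining $A$ is therefore at most
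\[
\mu_A^+(\sigma=-1\text{ on }\din A)\le e^{-2\beta|\partial A|}\,\frac{Z_A^-}{Z_A^+}=e^{-2\beta(|\partial A|+\Delta(A))}\le e^{-\beta|\partial A|}.
\]
The first inequality holds because changing the boundary condition to minus multiplies the unnormalized weight of each such configuration by $e^{2\beta|\partial A|}$. Summing over $A$, we find for large $\beta_0\ge1$ that
\begin{equation}\label{eq:cluster}
\begin{split}
&\mu_B^+(x\text{ lies in a minus cluster of diameter}\ge r)\\
&\qquad\le\sum_{n\ge\max(r,2d)}e^{(C(d)-\beta)n}\le\min\big(e^{-\beta},\tfrac12e^{-r}\big).
\end{split}
\end{equation}
The same holds with the signs exchanged. Taking $r=0$ proves (a).

\emph{Locality.} For (b) we may assume $B=B_x$. Put $B'=B\cap\Lambda(x,r)$. Under $\mu_B^+$, let $U$ be the union of the minus clusters that meet $B\setminus B'$. Let $B''$ be $B'$ with $U$ and the neighbors of $U$ removed. Given $U$, the spins on $B\setminus(B''\cup U)$ are plus, and the law on $B''$ is $\mu^+_{B''}$. So if $x\notin U$, the conditional probability of $\sigma_x=1$ is at least $\mu_{B'}^+(\sigma_x=1)$, by monotonicity. By \eqref{eq:cluster}, $\mu_B^+(x\in U)\le e^{-r}/2$. Therefore
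\[
1-\tfrac12e^{-r}\le\frac{\mu_B^+(\sigma_x=1)}{\mu_{B'}^+(\sigma_x=1)}\le1,
\]
and likewise with the signs exchanged. Inserting these bounds into \eqref{eq:cavity} proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
(a) By \eqref{eq:basic}, $g_B(x)$ is odd in $f$, and $\partial_zg_B(x)$ is a difference of two numbers in $[0,1]$. Also $|g_B(x)|\le4d$. The $3^d$ blocks that contain $x$ lie in $\Lambda(x,2R)$.

(b) By Lemma~\ref{lem:local}(b), replacing each $g_{A\cap Q}(x)$ by $g_{A\cap Q\cap\Lambda(x,r)}(x)$ changes $g_A^R(x)$ by at most $3^de^{-r}$. In coordinate $i$, the point $x_i$ lies in two long intervals and one short interval. Since $r\le R/2$, one of the long intervals contains $[x_i-r,x_i+r]\cap\Z$. The other long interval and the short one then have the same intersection with this set, and they carry opposite signs. After this cancellation in every coordinate, only $g_{A\cap\Lambda(x,r)}(x)$ remains.

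(c) Put $b(x)=\int_{\square_x}\varphi(y-y')\,dy'$. Then $|b|\le2^{-jd}$, the function $b$ is $2^{-j(d+1)}$-Lipschitz, and
\[
(\varphi*g^R)(y)=\sum_Q\sgn Q\sum_{x\in Q}b(x)g_Q(x).
\]
Only the blocks containing $z$ involve $f_z$. Since $\sum_{x\in Q}g_Q(x)=\Delta(Q)$,
\[
\partial_z(\varphi*g^R)(y)=\sum_{Q\ni z}\sgn Q\Big[b(z)\,m_Q(z)+\sum_{x\in Q}\big(b(x)-b(z)\big)\partial_zg_Q(x)\Big].
\]
In absolute value this is at most $C2^{-jd}(1+R^{d+1}2^{-j})\le C2^{-jd}$. It vanishes unless $|z-y|\le2^{j+3}+\sqrt d\,(2R+1)$, and the right side is at most $2^{j+4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Write $g=g^{R_k}$, $n=n_k$, $\ell=\ell_k$ and $M=2^{\ell/2}$. Then $4\le n\le M^2\le2n$. The indices $i$ and $j$ range over $\{n,\dots,2n-1\}$.

\textbf{Definition of $S_k$.} For a compactly supported probability measure $\lambda$ on $\R^d$, define a vector-valued measure $\Psi[\lambda]$ by
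\[
\int\varphi\,d\Psi[\lambda]=\int\!\!\int_0^1w\,\varphi(tw)\,dt\,\lambda(dw).
\]
The fundamental theorem of calculus gives, for smooth $F$,
\begin{equation}\label{eq:div}
F-\lambda*F=\dv(\Psi[\lambda]*F).
\end{equation}
Put $\psi_j=\Psi[\rho_{j+1}*\rho_{j+1}]*p_j$ and $v_j=\psi_j*g$. By \eqref{eq:div}, the function $\dv\psi_j$ is even and $\pi_j-\pi_{j+1}=p_j*\dv\psi_j$. Up to a constant factor, $\dv\psi_j$ and the components of $2^{-j}\psi_j$ satisfy the hypotheses of Lemma~\ref{lem:block}(c). Hence
\begin{equation}\label{eq:v}
2^{-j}|v_j|+|\dv v_j|\le C,\qquad 2^{-j}|\partial_zv_j(y)|+|\partial_z\dv v_j(y)|\le C\iota_j(z-y).
\end{equation}

Let $\cN$ be a $1/M$-net of the unit sphere with $|\cN|\le(3M)^d$. For $e\in\cN$, let $\lambda_{e,r}$ be the uniform probability measure on the centered disc of radius $r$ in the hyperplane $e^\perp$. With $\lambda=\lambda_{e,M2^j}$ and $\Psi=\Psi[\lambda]$, define two vectors and a matrix by
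\[
w=\Psi*\dv v_j,\qquad \bar v=\lambda*v_j,\qquad T_{ab}=\Psi_a*(v_j)_b .
\]
Note that $w\perp e$. Collect their entries in one vector $Y_{j,e}=\big(w,\ M\bar v,\ (M2^j)^{-1}T\big)$, and set
\[
V_j(y)=\max_{e\in\cN}|Y_{j,e}(y)|,\qquad S_k(z)^2=\sum_j2^{-jd}\int_{|y-z|\le2^{j+2}}V_j(y)^2\,dy .
\]

\textbf{Proof of (a).} For every $t\ge0$ let $U_t=p_t*u_A$ and $I_t=\int|\nabla U_t|$. The sequence $I_t$ is nonincreasing. It is bounded by the total variation of $u_A$, which is $|\partial A|$. We have
\begin{equation}\label{eq:flux}
\int g\cdot\big((\pi_j-\pi_{j+1})*u_A\big)=\int(\dv v_j)\,U_j=-\int v_j\cdot\nabla U_j .
\end{equation}
Fix $j$ and write $U=U_j$. Let $\chi=\rho_{j+1}*\dots*\rho_{j+\ell}$ and $\chi_x=\chi(\cdot-x)$. Then
\[
\int\chi_x\nabla U=\nabla U_{j+\ell}(x),\qquad \int|\nabla\chi|\le\frac{C}{M^22^j}.
\]
For each $x\in\R^d$, choose measurably $e(x)\in\cN$ with
\[
e(x)\cdot\nabla U_{j+\ell}(x)\ge(1-M^{-2})\,|\nabla U_{j+\ell}(x)|.
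\]
Let $\Pi_x$ be the orthogonal projection onto $e(x)^\perp$. Every vector $p$ satisfies $|\Pi_xp|^2\le2|p|\,(|p|-p\cdot e(x))$. With the convention $0/0=0$, it follows that
\begin{equation}\label{eq:tilt}
\iint\chi_x(y)\frac{|\Pi_x\nabla U(y)|^2}{|\nabla U(y)|}\,dy\,dx\le2E_j,\qquad E_j:=I_j-I_{j+\ell}+\frac{|\partial A|}{M^2}.
\end{equation}

Now fix $x$ and take $w,\bar v,T$ with $e=e(x)$. Write $\nabla_a$ for the derivative in the $a$-th spatial coordinate. By \eqref{eq:div} and the definitions,
\[
(v_j)_b=\bar v_b+\sum_a\nabla_aT_{ab},\qquad \sum_b\nabla_bT_{ab}=w_a .
\]
We integrate by parts twice. The second derivatives of $U$ cancel, and we get
\[
\int\chi_x\,v_j\cdot\nabla U=\int\chi_x\,(w+\bar v)\cdot\nabla U-\sum_{a,b}\int T_{ab}\big(\nabla_a\chi_x\,\nabla_bU-\nabla_b\chi_x\,\nabla_aU\big).
\]
Since $w\perp e(x)$, the absolute value of this expression is at most
\[
\int V_j\Big(\chi_x\,|\Pi_x\nabla U|+M^{-1}\chi_x\,|\nabla U|+2M2^j\,|\nabla\chi_x|\,|\nabla U|\Big).
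\]
Integrate over $x$. The last two terms contribute at most $CM^{-1}\int V_j|\nabla U|$. By the Cauchy--Schwarz inequality and \eqref{eq:tilt},
\[
\Big|\int v_j\cdot\nabla U_j\Big|\le C\sqrt{E_j}\,\Big(\int V_j^2\,|\nabla U_j|\Big)^{1/2}.
\]
By telescoping and $n\le M^2$, we have $\sum_jE_j\le(\ell+1)|\partial A|\le C\ell\,|\din A|$. The measure $|\nabla u_A|$ is the area measure on the faces dual to $\partial A$, so
\[
|\nabla U_j(y)|\le C2^{-jd}\,\#\{z\in\din A:|y-z|\le2^{j+2}\}.
\]
Thus $\sum_j\int V_j^2|\nabla U_j|\le C\sum_{z\in\din A}S_k(z)^2$. Summing \eqref{eq:flux} over $j$ and using the Cauchy--Schwarz inequality once more proves (a).

\textbf{Proof of (b).} As inequalities between measures,
\[
\big|\Psi[\lambda_{e,M2^j}]\big|\le\int_0^{M2^j}\lambda_{e,r}\,dr,\qquad M2^j\,\lambda_{e,M2^j}\le2^{d-1}\int_{M2^j}^{2M2^j}\lambda_{e,r}\,dr .
\]
Together with \eqref{eq:v}, they give $|Y_{j,e}|\le CM2^j$ and
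\begin{equation}\label{eq:dY}
|\partial_zY_{j,e}(y)|\le C\,a_{j,e}(z-y),\qquad a_{j,e}:=\int_0^{2M2^j}\lambda_{e,r}*\iota_j\,dr .
\end{equation}
The function $a_{j,e}$ is bounded by $2M2^{j(1-d)}$ and is supported in the ball of radius $(2M+16)2^j$. Since $(2M+20)2^j\le2^{3n}$, the variable $S_k(z)$ depends only on $f|_{\Lambda(z,L_k)}$. In each coordinate, $S_k(z)^2$ has Lipschitz constant at most $C\sum_jM^22^{j(2-d)}\le C$.

\textbf{Proof of (c).} Fix $j$, $e$, $y$ and $0<r\le2M2^j$. Put $\bar r=\max(r,2^j)$, and let $b(z)=(\lambda_{e,r}*\iota_j)(z-y)$ for $z\in\Z^d$. Then $\sum_zb(z)\le C$ and $b\le C2^{-j}\bar r^{\,1-d}$, and $b$ is supported in a slab of width $2^{j+5}$. A ball of radius $2^t$, $t\ge0$, contains at most $C2^{t(d-1)}\min(2^t,2^j)$ lattice points of this slab. Since $d\ge3$, the sum of $b$ over the ball is at most
\[
C\min\big(1,\,4^t/\bar r^{\,2}\big)\min\big(1,\,2^{t-j}\big).
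\]
Moreover $\kappa(x)\le C\sum_{t\ge0}4^{-t}(1+t)^{-s}\mathbf 1\{|x|\le2^t\}$. We sum separately over the ranges $t\le j$, $2^j<2^t\le\bar r$ and $2^t>\bar r$. The middle range has at most $C\ell$ terms, so
\[
\sup_x\sum_zb(z)\,\kappa(x-z)\le C\ell\,n^{-s}\,\bar r^{\,-2}.
\]
Consequently, two such functions satisfy $\langle b,b'\rangle_\kappa\le C\ell n^{-s}\max(\bar r,\bar r')^{-2}$.

Choose arbitrary $e_j\in\cN$ and $y_j\in\R^d$ for each $j$, and write $a_j=a_{j,e_j}(\cdot-y_j)$. For $i\le j$,
\begin{align}
\langle a_i,a_j\rangle_\kappa&\le C\ell n^{-s}\int_0^{2M2^i}\!\!\int_0^\infty\frac{dr'\,dr}{\max(r,r',2^j)^2}\notag\\
&=2C\ell n^{-s}\int_0^{2M2^i}\frac{dr}{\max(r,2^j)}\le C\ell n^{-s}\min\big(\ell,\,M2^{i-j}\big).\label{eq:gram}
\end{align}
So the symmetric matrix $(\langle a_i,a_j\rangle_\kappa)_{i,j}$ has row sums, and hence operator norm, at most $C\ell^3n^{-s}$. Apply \eqref{eq:U} to $\sum_jc_ja_j$, where $c_j\ge0$ and $\sum_jc_j^2=1$, and maximize over $(c_j)$. This gives
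\[
\sum_j\Big(\sum_za_j(z)|\zeta_z|\Big)^2\le C\ell^3n^{-s}\qquad\text{for all }\zeta\in\cU .
\]
The choice of $(e_j,y_j)$ was arbitrary. By \eqref{eq:dY} and the triangle inequality, $S_k(z)$ is therefore $C(\ell^3n^{-s})^{1/2}$-regular.

Each component of $Y_{j,e}(y)$ is odd in $f$, and hence centered. By \eqref{eq:dY} and \eqref{eq:gram} with $i=j$, it is $C\ell n^{-s/2}$-regular. Since $\log|\cN|\le C\ell$, Lemma~\ref{lem:conc}(b) gives $\EE V_j(y)^2\le C\ell^3n^{-s}$. Summing over the $n$ scales, $\EE S_k(z)^2\le C\ell^3n^{1-s}$. A last application of Lemma~\ref{lem:conc}(b) yields
\begin{align*}
\EE\max_{z\in B}S_k(z)^2&\le2\max_{z\in B}\big(\EE S_k(z)\big)^2+2\,\EE\max_{z\in B}\big|S_k(z)-\EE S_k(z)\big|^2\\
&\le C\ell^3n^{-s}\,(n+\log|B|).\qedhere
\end{align*}
\end{proof}

\end{document}
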